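\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Di}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\del}{\partial}
\newcommand{\dba}{\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\vt}{\vartheta}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\osc}{osc}

\title{On the Scattering Method without Coefficients and
Determination of Planar Diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{center}
\parbox{12cm}{\small {\bf Abstract:}
We show that in the plane Harnack's inequality implies uniqueness in
Calder\'on's problem. Boundary measurements determine all the interior
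solutions, up to one quasiconformal change of variables. No ellipticity,
symmetry or regularity is assumed, nor even that the diffusion has
coefficients.}
\end{center}

\section{Introduction}

Nachman \cite{nachman} solved the planar inverse conductivity problem by
means of a $\dba$-equation in the frequency of exponentially growing
solutions. Brown and Uhlmann \cite{BU} lowered the regularity to one
derivative. Cheng and Yamamoto \cite{CY} and Tamasan \cite{tamasan}
determined and reconstructed convection coefficients in $L^p$, $p>2$.
Astala and P\"aiv\"arinta \cite{AP} reached bounded measurable
conductivities, and with Lassas \cite{APL} anisotropic ones, which are
determined up to a quasiconformal map. Degenerate conductivities were
treated by Astala, Lassas and P\"aiv\"arinta \cite{ALP} under exponential
or doubly exponential integrability conditions, and by Nachman, Regev and
Tataru \cite{NRT} when $\log\sigma\in\dot H^1$. Recently Harrach
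\cite{harrach} gave a new proof of \cite{AP} and extended it to local data.

Each of these works uses a particular form of the equation to show that, in
suitable coordinates, the special solutions are close to $e^{ikz}$ on a
logarithmic scale as $k\to\infty$. We show here that neither the equation
nor this asymptotic behavior is needed.

By a \emph{medium} we mean a rule which assigns to every open subset of
$\C$ a real vector space of continuous functions containing the constants.
These functions are called \emph{solutions}, and we require the following.
\begin{itemize}
\item[(H1)] Being a solution is a local property.
\item[(H2)] On every disc the Dirichlet problem with continuous data is
solvable.
\item[(H3)] There is $H$ such that $\sup_Bu\le H\inf_Bu$ for every disc $B$
and every solution $u\ge0$ in $2B$.
\item[(H4)] Outside a compact subset of the unit disc $\Di$, the solutions
are the harmonic functions.
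\end{itemize}
The first three conditions describe the steady states of a diffusion which
satisfies Harnack's inequality. The last one corresponds to the compact
support assumption in \cite{tamasan}. Provided that they reduce to the
Laplace equation as in (H4), examples are
$\nabla\cdot\sigma\nabla u+b\cdot\nabla u=0$ with $\sigma$ a measurable,
uniformly elliptic, possibly non-symmetric matrix and $b\in L^p$, $p>2$,
uniformly elliptic equations $\sum a_{ij}\del_i\del_ju=0$ with measurable
coefficients (see \cite{GT}), and $\nabla\cdot\sigma\nabla u=0$ with
$\sigma$ a symmetric matrix whose eigenvalues are comparable to any
Muckenhoupt $A_2$ weight \cite{FKS,HKM}.

Let $u_f$ be the solution in $\Di$ with boundary values $f$. By (H4) the
Dirichlet-to-Neumann map $\Lambda f=\del_\nu u_f$ has its usual meaning.
Let $\Lambda_0$ be the map of the Laplacian and $\Lambda'=\Lambda-\Lambda_0$.
The next two theorems make up the scattering method for media.

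\begin{theorem}[Forward Scattering]\label{forward}
Every medium has complex solutions $U(z,k)=e^{ikz}(1+O(1/|z|))$ in the whole
plane, $k\ne0$, with the following properties. Extended by $U(z,0)=1$, the
function $U$ is continuous, never vanishes, and satisfies
\begin{equation}\label{dbar}
\frac{\del U}{\del\ol k}=\tau(k)\ol U,\qquad
\tau(k)=\frac1{4\pi\ol k}\int_{\del\Di}e^{i\ol{kz}}\Lambda'U(\cdot,k)\,ds,
\qquad|\tau|\le1 .
\end{equation}
Both $\tau$ and the values of $U$ for $|z|\ge1$ depend only on $\Lambda$.
Normalize $\log U(z,0)=0$. Every sequence $R_j\to\infty$ has a subsequence
along which
\begin{equation}\label{limit}
R_j^{-1}\log U(z,R_j\ka)\to\Phi(z,\ka)\quad\text{in }L^1_{loc}(\C^2).
\end{equation}
The limit is continuous, and for $\ka\neq0$ the map $\Phi(\cdot,\ka)$ is a
$K$-quasiconformal homeomorphism of $\C$, with $K=K(H)$.
\end{theorem}

\begin{theorem}[Inverse Scattering]\label{inverse}
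If two media have the same scattering transform $\tau$, then there is a
quasiconformal homeomorphism $F$ of $\C$ such that $U_1(z,k)=U_2(F(z),k)$
for all $z$ and $k$.
\end{theorem}

Their application to boundary measurements is our main result.

\begin{theorem}\label{main}
Two media have the same Dirichlet-to-Neumann map if and only if there is a
quasiconformal homeomorphism $F$ of $\Di$, equal to the identity near
$\del\Di$, such that $u^1_f=u^2_f\circ F$ for all $f\in C(\del\Di)$.
\end{theorem}

The two media need not be of the same kind. In probabilistic terms, the
first diffusion started at $z$ and the second started at $F(z)$ have the
same exit distribution, for every $z\in\Di$.

We do not prove that $\Phi$ is linear in $\ka$, or that it is independent
of the sequence. We replace these facts by a topological rigidity statement
for a recurrent limit, proposition \ref{rigid}.

Several ideas come from earlier work. The boundary integral equation is
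Nachman's \cite{nachman}. The bound for $\tau$ by Schwarz's lemma and the
comparison of winding numbers in $k$ are from \cite{AP}. The planarity
count in lemma \ref{doubling} is in the spirit of Tutte \cite{tutte} and of
Bou-Rabee, Cooperman and Ganguly \cite{BCG}. For the relation between growth
and sign changes see Nazarov, Polterovich and Sodin \cite{NPS}. Standard
facts on quasiconformal maps, the degree of Sobolev maps and pseudo-analytic
functions can be found in \cite{AIM}.

\section{Proof of the theorem \ref{forward}}

Condition (H3) gives the strong maximum principle and scale invariant
H\"older estimates. Harmonic measure on discs, supersolutions and Perron's
method are then available as usual. We write $C,c$ for positive constants.
In lemmas \ref{decay} and \ref{doubling} they depend only on $H$.

\begin{lemma}\label{decay}
There is $C_0$ with the following property. Let $v\ge0$ be continuous in
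$B(x,C_0r)$ and a solution in $P=\{v>0\}$. If the components of $P$ are
simply connected and $v$ has a zero in $\ol B(x,r)$, then
$\sup_{B(x,r)}v\le\frac18\sup v$.
\end{lemma}
\begin{proof}
First we show that a supersolution $w\ge0$ in $4B$ with $w\geq1$ on $B$
satisfies $w\ge c$ on $2B$. Some closed half $A$ of $\del B$ has harmonic
measure at least $1/2$ at the center. The infimum of the nonnegative
supersolutions in $4B$ which are at least $1$ on $A$ is a solution in the
connected set $4B\setminus A$, and it is at least $1/2$ at the center. A
Harnack chain bounds it below on $\del(2B)$, and the minimum principle
applies to $w$.

Now let $v(0)=0$ and $v\le1$ on $B(0,6r)$. Consider
$[-4r,4r]\times[2r,3r]$ and its rotations by right angles. Since $P$
contains no loop around $0$, in one of these four rectangles $P$ does not
join the two end squares. There, keep $v$ on the components which meet the
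first end square and replace it by zero elsewhere. One minus this function
is a supersolution equal to $1$ on the second end square. Chaining the
first step gives $v\le1-c$ on a disc of radius $r/4$ in the first square,
and then, with a smaller $c$, on $B(0,2r)$. Iterate over scales.
\end{proof}

\begin{lemma}\label{index}
Let $u$ be a real solution in $\C$ and $r>1$. If $\del u\ne0$ on $|z|=r$,
then its winding number on this circle is nonnegative.
\end{lemma}
\begin{proof}
This is Morse's count. Perturb the circle so that the restriction of $u$ to
it has nondegenerate critical points with distinct values. Among the
critical points where $\nabla u$ points inward, let $m_0$ be minima and
$m_1$ maxima. The winding number is $m_0-m_1-1$.

In the closed disc, every component of $\{u<a\}$ contains one of the $m_0$
minima, by the minimum principle. Let $p$ be one of the $m_1$ maxima. The
two boundary arcs next to $p$ lie in different components of $\{u<u(p)\}$,
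since otherwise a loop on which $u\le u(p)$ would enclose larger values.
These components merge as $a$ passes $u(p)$. The $m_0$ minima can undergo
at most $m_0-1$ mergers, so $m_1\le m_0-1$.
\end{proof}

We now construct $U$. Faddeev's Green function
$G_k(z)=\frac1{2\pi}\re E_1(-ikz)$, where $E_1$ is the exponential
integral, satisfies $-\Delta G_k=\delta_0$ and
\[
|G_k|\le\frac{C|e^{ikz}|}{|kz|},\qquad
\del_zG_k=-\frac{e^{ikz}}{4\pi z},\qquad
\del_{\ol k}G_k=-\frac{e^{-i\ol{kz}}}{4\pi\ol k}.
\]
With $G_0=-\frac1{2\pi}\log|z|$ we have the everywhere convergent expansion
\begin{equation}\label{green}
G_k(z)=G_0(z)-\tfrac1{2\pi}\log|k|+\re\sum_{m\ge0}c_m(kz)^m .
\end{equation}
Let $\mathcal S_k$ be the single layer potential of $G_k$ on $\del\Di$. By
(H4) the operator $\Lambda'$ is smoothing, so
\begin{equation}\label{bie}
f_k+\mathcal S_k\Lambda'f_k=e^{ikz}
\end{equation}
is a Fredholm equation in $C(\del\Di)$. By the jump relations, $u_{f_k}$ in
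$\Di$ and $e^{ikz}-\mathcal S_k\Lambda'f_k$ outside $\Di$ together form a
solution $U(\cdot,k)$ in $\C$.

A real solution of the homogeneous equation gives in the same way a
solution $u$ for which $e^{-ikz}\del u$ is holomorphic in $|z|>1$ and
vanishes at infinity. By lemma \ref{index} this function is zero. Since $u$
decays along a ray, $u=0$. Thus \eqref{bie} is uniquely solvable for
$k\ne0$. Differentiating it in $\ol k$, and using that
$\mathcal S_k\Lambda'$ is a real operator, we get the equation in
\eqref{dbar} for $k\neq0$.

For small $k$ we work modulo constants, which $\Lambda'$ annihilates. On
this quotient $I+\mathcal S_0\Lambda'$ is invertible. Indeed an element of
the kernel gives a solution of the form $c+c'\log|z|+o(1)$, which is
constant by the maximum principle. Now \eqref{green} and \eqref{bie} give
\begin{equation}\label{small}
\Lambda'f_k=O(|k|),\qquad f_k=1+O(|k\log|k||).
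\end{equation}
Hence $U$ is continuous at $k=0$, and the equation holds there in the sense
of distributions.

For $|z|>1$ write $\del U=ike^{ikz}a(z)$ and $\del\ol U=ike^{ikz}b(z)$. The
functions $a,b$ are holomorphic, $a(\infty)=1$, and $|zb|\to|\tau|$ at
infinity. Lemma \ref{index}, applied to $\re(\omega U)$ with $|\omega|=1$,
shows that $\omega a+\ol\omega b$ has no zeros. Therefore $|b|<|a|$.
Schwarz's lemma gives $|b/a|\le1/|z|$ and $|\tau|\le1$.

\begin{lemma}\label{strips}
The function $U$ has no zeros. For $k\ne0$ and $\phi\in\R$ put
\[
\vt=\im\log U,\qquad u_\phi=\re(e^{-i\phi}U),\qquad
S_\phi=\{|\vt-\phi|<\pi/2\}.
\]
Then $S_\phi\cap\{u_\phi>m\}$ is connected for every $m\ge0$.
\end{lemma}
\begin{proof}
Near infinity $\log U-ikz$ is bounded and its gradient tends to zero. Thus
there are positively oriented global coordinates $\xi,\eta$ on $\C$ in
which $U=e^{\xi+i\eta}$ outside a square $|\xi|,|\eta|\le M$. Let $L_n$ and
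$R_n$ be the parts of $\{|\eta-\phi-n\pi|<\pi/2\}$ where $\xi<-M$ and
$\xi>M$. By the maximum principle each $L_n$ is joined in
$\{u_\phi\ne0\}$ to some $R_{m(n)}$, and we can take $m(n)=n$ for large
$|n|$. Consecutive paths are disjoint, as $u_\phi$ has opposite signs on
them. So $m(n)$ is strictly increasing, and $m(n)=n$ for all $n$.

Suppose that $U(z_0)=0$. All paths in $\{u_\phi>0\}$ from infinity in $L_0$
to infinity in $R_0$ leave $z_0$ on the same side, by the minimum
principle. This side is locally constant in $\phi$, but it is different as
$\phi\to+\infty$ and as $\phi\to-\infty$. This is a contradiction.

Finally, every component of $S_\phi\cap\{u_\phi>m\}$ meets $\{\xi>M\}$ by
the maximum principle, and the part of the set lying there is connected.
\end{proof}

We call $S_\phi$ a \emph{strip}. It has a left end, where $U\to0$, and a
right end. The sets $\{\vt>m\}$ and $\{\vt<m\}$ are unions of overlapping
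strips, so they are connected and unbounded. Hence $\vt$ satisfies the weak
maximum and minimum principles. Also, a path in $S_\phi$ from the left end
to the right end has $\{\vt\ge\phi+\pi/2\}$ on its left hand side and
$\{\vt\le\phi-\pi/2\}$ on its right hand side.

\begin{lemma}\label{growth}
For $|k|\ge1$ we have $|\log U(z,k)-ikz|\le C|k|$. The functions
$\ka\mapsto R^{-1}\log U(z,R\ka)$, $R\ge1$, are bounded in $W^{1,4}_{loc}$,
locally uniformly in $z$.
\end{lemma}
\begin{proof}
We imitate the area theorem. Let $u=\re U(\cdot,k)$, $u'=\re U(\cdot,1)$, and
\[
g=\log\frac{\del u}{\del u'}=i(k-1)z+\log k+\sum_{n\ge1}g_nz^{-n},\qquad
A(r)=\sum_{n\ge1} n|g_n|^2r^{-2n}.
\]
Let $\iota(\zeta)$ be the winding number of $g$ about $\zeta$ on $|z|=r$.
Lemma \ref{index} for $u-e^xu'$ gives $\sum_n\iota(x+2\pi in)\ge0$ for
almost all real $x$. Hence $\int\iota(x+iy)\,dy$ is at least $-2\pi$ times
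the number of points of the circle where $\re g=x$. Integration in $x$ gives
\[
\pi\big(|k-1|^2r^2-A(r)\big)\ge-2\pi\oint|dg|.
\]
It follows that $A\le C|k|^2+C\sqrt{-A'}$ on $(1,2)$. If $A(2)\ge2C|k|^2$,
then $(1/A)'\ge c$ on $(1,2)$, so $A(2)\le1/c$. In either case
$A(2)\le C|k|^2$. Since $|b/a|\le1/|z|$, the function $h=\log a$ satisfies
$|h|+|zh'|\le C|k|/|z|$ for $|z|\ge3$.

The gradient of $U-e^{ikz+h}$ is thus at most $C|k||e^{ikz+h}|/|z|$.
Integrate it along a ray from $z$ which stays at distance $|z|/2$ or more
from the origin, and on which $\re(ik\zeta)$ decreases at the rate $|k|/2$.
We get $U=e^{ikz+h}(1+O(1/|z|))$ for $|z|\ge C$, uniformly in $|k|\ge1$.
This proves the estimate for these $z$.

For bounded $z$, the maximum principle gives $\log|U|\le C(1+|k|)$. The
function $R^{-1}\log U(z,R\ka)$ vanishes at $\ka=0$, its $\dba$-derivative
is bounded by $1$, and its real part is locally bounded above. Subtract a
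Cauchy transform and apply the Borel--Carath\'eodory inequality to obtain
the remaining claims.
\end{proof}

\begin{lemma}[Doubling]\label{doubling}
For every disc $B$ and every $k\neq0$,
\[
\log\frac{\sup_{2B}|U|}{\sup_B|U|}\le C(1+\osc_{5B}\vt).
\]
\end{lemma}
\begin{proof}
Take the radius of $B$ as the unit of length. Choose $u=u_\phi$ with
$\sup_{2B}|u|=\sup_{2B}|U|$, and let $\eps=\sup_B|U|$. By lemma
\ref{strips}, for each $a>0$ at most $N=2+\osc_{5B}\vt$ components of
$\{|u|>a\}$ meet $5B$.

Take a square grid of mesh $s=c_1/N$ in $4B$, and let $s'=(C_0+2)s$. The
small constant $c_1$ is chosen below. Consider the grid points $x$ such
that $|u|\le2^m\eps$ on $\ol B(x,s')$, and let $A_m$ be the connected
cluster of such points which contains the grid points of $\frac12B$. We
claim that $\#A_{m+1}\ge\#A_m+N$ whenever $2^m\eps<\sup_{2B}|u|$. There are
at most $CN^2$ grid points, so this proves the lemma.

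By the maximum principle, a path on which $|u|>2^m\eps$ runs from $2B$ to
infinity. There are $c/s$ grid paths with bounded overlap from $\frac12B$
to within $2s$ of this path: follow parallel lines, and then concentric
circles of radii between $2$ and $3$. If $c_1$ is small, we can therefore
select $3N$ edges $xx'$, at mutual distances over $10s'$, with $x\in A_m$
and $x'\notin A_m$. Suppose that $n$ of them have $x'\notin A_{m+1}$. It is
enough to show that $n\le2N$.

Put $a=2^{m+1}\eps$. For each of these $n$ edges there are
$y\in\ol B(x',s')$ with $|u(y)|>a$ and $y'\in\ol B(x,s')$ with
$|y-y'|\le s$. Let $Z$ be the component of $\{|u|<a\}\cap B(y,C_0s)$ which
contains $y'$. It is simply connected. If $u=a$ on all of
$\del Z\cap B(y,C_0s)$, then lemma \ref{decay} for $(a-u)1_Z$ gives
$u(y')\ge3a/4$, whereas $|u(y')|\le a/2$. The same holds for $-u$. So $y'$
is joined inside $Z$ to a point where $u=a$ and to a point where $u=-a$.

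Choose $a'\in(a/2,a)$ such that $u>-a'$ on all paths of the first kind and
$u<a'$ on all paths of the second kind. In each component of $\{|u|>a'\}$,
join the endpoints which lie there by a tree. These trees and the grid
graph of $A_m$ are at most $N+1$ disjoint connected sets. Each $y'$ is
joined to three of them, by the two paths and the segment $[y',x]$, stopped
at their first contact with one of the sets. The tripods of different edges
are disjoint. We get a planar bipartite graph with $3n$ edges and at most
$n+N+1$ vertices. Euler's formula gives $3n\le2(n+N+1)-4$, so $n\le2N$.
\end{proof}

Now fix $\ka\ne0$ and write $R_j^{-1}\log U(\cdot,R_j\ka)=\lambda_j+i\theta_j$
and $R=R_j$. All estimates are on bounded sets, where $\lambda_j$ and
$\theta_j$ are uniformly bounded by lemma \ref{growth}.

\begin{lemma}\label{compact}
Along a subsequence, $\theta_j\to\theta$ locally uniformly and
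$\lambda_j\to\lambda$ almost everywhere, with
$\lambda,\theta\in W^{1,2}_{loc}$. For almost every $x$ and all $r\le1$,
\begin{equation}\label{envelope}
\limsup_j\sup_{B(x,r)}\lambda_j\le\lambda(x)
+C(H)\sum_{i\ge0}\osc_{B(x,5\cdot2^{-i}r)}\theta .
\end{equation}
\end{lemma}
\begin{proof}
Let $B_i$ be discs of radius $r$ with disjoint doubles, and let
$N_i=\osc_{B_i}\vt$. Consider the disjoint strips $S_{n\pi}$. If $N_i$ is
large, then at least $cN_i$ of them are crossed from side to side by a
segment in $B_i$ and have area at most $Cr^2/N_i$ in $2B_i$.

Fix a strip $S=S_\phi$ and a path in it from the left end to the right end.
The path meets each of the segments $\sigma_i$ thus selected in $S$. Number
them in the order in which they are first met, and let
$M_i=\max_{\sigma_i}u_\phi$. Since $\vt=\phi$ somewhere on $\sigma_i$, we
have $|\log M_i|\le CR$. The component of $S\setminus\sigma_{i+1}$
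containing the left end contains $\sigma_i$ but not the right end. Hence
$u_\phi\le M_{i+1}$ on it. At least half of the concentric circles in
$2B_i\setminus B_i$ meet $S$ in length at most $Cr/N_i$. Lemma \ref{decay},
applied along these circles, gives $\log M_{i+1}-\log M_i\ge cN_i$. For the
last segment use the bound $e^{CR}$ in place of $M_{i+1}$.

Sum over $i$ and over the $O(R)$ strips. We get
$\sum N_i^2\le C(R^2+r^{-2})$, and so
\begin{equation}\label{energy}
\|\osc_{B(\cdot,r)}\theta_j\|_{L^2}\le C(r+1/R).
\end{equation}
Use this with $r=1/R$ along circles, together with the maximum principle
for $\theta_j$. The usual length--area argument gives
$(\osc_{B(x,r')}\theta_j)^2\le C/\log(1/r')$ for $1/R\le r'\le1/2$. So a
subsequence of $\theta_j$ converges locally uniformly, and the limit is in
$W^{1,2}_{loc}$ by \eqref{energy}.

Let $E_j(x,r)=\sup_{B(x,r)}\lambda_j$. Lemma \ref{doubling} and
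\eqref{energy}, summed over dyadic scales, give
$\|E_j(\cdot,r)-E_j(\cdot,1/R)\|_{L^2}\le Cr$ for $r\geq1/R$. Next,
$E_j(\cdot,1/R)-\lambda_j\to0$ in measure. Indeed, outside a set of measure
$C/T^2$ the oscillation of $\vt$ on $B(x,C/R)$ is at most $T$. There,
doubling and the H\"older estimate show that every square of side at most
$1/R$ splits into $C_T$ equal squares, such that $\sup|U|$ on each of them,
and $\inf|U|$ on one of them, is at least $c_T$ times the supremum on the
whole square. After $m$ steps, $|U|$ is at least $c_T^m$ times the initial
supremum outside a fraction $(1-1/C_T)^m$ of the area. This proves the
convergence in measure.

Thus $\|E_j(\cdot,r)-\lambda_j\|_{L^2}\le Cr+o(1)$. Since
$E_j(x+h,r)\le E_j(x,2r)$ for $|h|\le r$, we get
$\sup_{|h|\le r}\|\lambda_j(\cdot+h)-\lambda_j\|_{L^2}\le Cr+o(1)$. A
subsequence therefore converges in $L^2$ and almost everywhere to some
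$\lambda\in W^{1,2}_{loc}$. We may assume that $\sup_B\lambda_j$ converges
for every rational disc $B$. Then Fatou's lemma shows that
$\limsup_jE_j(x,r)\downarrow\lambda(x)$ as $r\to0$, for almost every $x$.
Now \eqref{envelope} follows from lemma \ref{doubling}.
\end{proof}

\begin{lemma}\label{qr}
The map $\lambda+i\theta$ is $K$-quasiregular, with $K=K(H)$.
\end{lemma}
\begin{proof}
A monotone $W^{1,2}$ function in the plane is differentiable almost
everywhere. At such points of $\theta$, \eqref{envelope} gives
$|\nabla\lambda|\le C(H)|\nabla\theta|$ almost everywhere. It remains to
bound the Jacobian from below by $c(H)|\nabla\theta|^2$.

Almost every point is a point of differentiability of $\theta$, a Lebesgue
point of $\nabla\lambda$, and, for some $T$, a density point of the set
where the right side of \eqref{envelope} is at most $\lambda(x)+Tr$ for all
$r\le1$. Center Cartesian coordinates $x,y$ at such a point and rotate them
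so that $\nabla\theta=(0,p)$. We may assume $p>0$. Let $\ell$ be the affine
approximation of $\lambda$ there.

Fix a small $\eps$, take $\delta$ small, and let $Q=[-3\delta,3\delta]^2$.
Then $|\lambda-\ell|\le\eps\delta$ on the vertical lines of $Q$, except for
a set of abscissas of measure $\delta/10$. Also
$|\theta_j-\theta(0)-py|\le\eps p\delta$ on $Q$ for large $j$. By averaging
in $\phi$, choose $\phi=\phi_j$ such that $R^{-1}\log|u_\phi|\to\lambda$ in
measure, and write $u=u_\phi$. Of the strips $S_{\phi+n\pi}$, at least
$cp\delta R$ meet $Q$ in a set of area at most $C\delta/(pR)$ which lies
within $2\eps\delta$ of a line $y=y_n$, $|y_n|\le\delta$. Let $S$ be one of
them.

The middle level set of $\vt$ in $S$ separates the plane. So there is a
polygonal path $\gamma$ from the left end of $S$ to the right end on which
$|u|\ge|U|/2\ge e^{-CR}$. Let $I=\{\delta\}\times[-3\delta,3\delta]$. By
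the remark after lemma \ref{strips}, every path in $S$ from the left end to
the right end crosses $I$ algebraically once in the direction of increasing
$x$. Let $\beta$ be the first subarc of $\gamma$ which crosses
$Q\cap\{x\le\delta\}$ from $x=-3\delta$ to $I$. Let $P$ be the component of
$S\setminus I$ containing $\beta\setminus I$. Before $\beta$, the algebraic
number of crossings of $I$ by $\gamma$ is nonpositive. Hence $P$ does not
contain the right end. By the maximum principle, and by \eqref{envelope} at
a point within $\eps\delta$ of $(\delta,y_n)$,
\[
\sup_P|u|\le\sup_{I\cap S}|u|\le\exp R\big(\ell(\delta,y_n)+CT\eps\delta\big).
\]

For $-3\delta<t<\delta$ let $m(t)$ be the supremum of $|u|$ on the section
$P\cap Q\cap\{x=t\}$. It is quasiconvex in $t$, and $|\log m|\le CR$. If
the section has length less than $s$, then lemma \ref{decay} gives
$m(t)\le\frac18\max m(t\pm C_0s)$. We use this twice. With $s=C/(pR)$ it
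applies outside a set of $t$ of measure $\delta/10$, and so
\[
m(t)\le e^{-c(H)p\delta R}\sup_P|u|,\qquad-2\delta\le t\le0 .
\]
With $s=c'\delta/R$ and $c'$ small it can apply only on a set of measure
$\delta/10$, because $|\log m|\le CR$. Hence the part of $P\cap Q$ where
$-2\delta\le x\le0$ and $|\lambda-\ell|\le\eps\delta$ has area at least
$c'\delta^2/R$.

The union of these parts over our strips has area bounded below
independently of $j$. So for large $j$ it contains a point where
$R^{-1}\log|u|\ge\ell-2\eps\delta$. Comparing this with the last two
displays and letting $\eps\to0$, we get $3\lambda_x\ge c(H)p$. The Jacobian
is $\lambda_xp$.
\end{proof}

By lemma \ref{growth}, $\lambda+i\theta=i\ka z+O(|\ka|)$, so this
quasiregular map is a homeomorphism. Take a diagonal subsequence over
rational $\ka$ and use the equicontinuity in $\ka$ from lemma \ref{growth}.
This proves theorem \ref{forward}. We record three more facts about the
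subsequence, the last of which follows from \eqref{envelope} and the
H\"older continuity of $\Phi$.
\begin{itemize}
\item[(C1)] For almost every $z$, \eqref{limit} holds locally uniformly in
$\ka$.
\item[(C2)] The imaginary parts converge for all $z$ and $\ka$.
\item[(C3)] For $\ka=1$ and all $z$, \
$\re\Phi(z,1)=\lim_{r\to0}\limsup_j\sup_{B(z,r)}\lambda_j$.
\end{itemize}

\section{Proof of the theorem \ref{inverse}}

Consider the pairs $(\Phi_1,\Phi_2)$ of limits \eqref{limit} of the two
media along a common sequence. They form a nonempty compact set in the
locally uniform topology, invariant under the rescalings
$\Phi\mapsto t^{-1}\Phi(\cdot,t\,\cdot)$. By Birkhoff's recurrence theorem
we can fix a pair such that, for some $t_n\to\infty$,
\begin{equation}\label{recur}
t_n^{-1}\Phi_i(z,t_n\ka)\to\Phi_i(z,\ka)\quad\text{locally uniformly},\quad i=1,2.
\end{equation}

Call a map $D\in W^{1,4}_{loc}(\C)$ \emph{admissible} if almost everywhere
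either $\det\nabla D>0$ or $\nabla\im D=0$. Call it \emph{flat} at a point
if $\im D$ is constant near that point. Let $O$ be open and bounded, and
$\zeta\notin D(\del O)$. The integral formula for the degree shows that, for
admissible $D$,
\begin{equation}\label{degree}
\deg(D,O,\zeta)\ge0,\ \text{ with equality only if $D$ is flat on }
O\cap D^{-1}(\zeta).
\end{equation}
In particular $\im D$ satisfies the weak maximum and minimum principles.

\begin{lemma}\label{admissible}
Every difference $\Phi_i(z,\cdot)-\Phi_l(w,\cdot)$, $i,l\in\{1,2\}$, is
admissible.
\end{lemma}
\begin{proof}
By (C1), the difference $d=\alpha+i\beta$ is a locally uniform and weak
$W^{1,4}_{loc}$ limit of differences $d_j=\alpha_j+i\beta_j$ of rescaled
logarithms, taken at points tending to $z$ and $w$. By \eqref{dbar},
$|\dba d_j|\le2|\sin R_j\beta_j|$. Hence
\[
\det\nabla d_j\ge\tfrac12|\nabla\beta_j|^2-8\sin^2R_j\beta_j .
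\]
Multiply by $\chi(R_j\beta_j)$, where $\chi=(\sin^2+\eps^2)^{-1}$. If $X$
is a primitive of a periodic function with mean $m$, then
$R_j^{-1}X(R_j\beta_j)\to m\beta$ locally uniformly. Apply this to $\chi$
and $\sqrt\chi$, and denote their means by brackets. Weak continuity of
Jacobians and lower semicontinuity give
\[
\langle\chi\rangle\det\nabla d\ge
\tfrac12\langle\sqrt\chi\rangle^2|\nabla\beta|^2-8\quad\text{a.e.}
\]
Both means tend to infinity as $\eps\to0$.
\end{proof}

The real part of an admissible map may have local extrema in flat regions.
We remove them by a version of Lebesgue's straightening. Say that $D$ has
\emph{degree one} if it is proper and winds once on large circles. If $D$
is also admissible, then for each disc $B$ exactly one component $E_D(B)$
of $D^{-1}(B)$ has degree one, and the others have degree zero. Let
$P_D(\zeta)$ be the continuum $\bigcap_r\ol{E_D(B(\zeta,r))}$ together with
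the bounded components of its complement.

\begin{lemma}\label{sharp}
The sets $P_D(\zeta)$ partition the plane. We have $D=\zeta$ on
$\del P_D(\zeta)$ and $\im D=\im\zeta$ on $P_D(\zeta)$. Define
$D^\sharp=\zeta$ on $P_D(\zeta)$. If $D_e$, $|e|\le1$, is a continuous,
uniformly proper family of admissible maps of degree one, then
$D_e^\sharp(\ka)$ is continuous in $(e,\ka)$. If
$D_e^\sharp(\ka)-D_e^\sharp(\ka')$ does not vanish on $|e|=1$, then its
winding number on this circle is zero.
\end{lemma}
\begin{proof}
Clearly $D=\zeta$ on $\del P_D(\zeta)$. So on the interior the degree about
any other value is zero. By \eqref{degree}, $\im D$ is constant on
$P_D(\zeta)$, and this set misses $E_D(B)$ if $\zeta\notin\ol B$. Hence the
sets are disjoint. By stability of the degree they are upper semicontinuous
in $(D,\zeta)$.

Each set has arbitrarily small simply connected neighborhoods. Therefore
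paths and homotopies in $(e,\zeta)$ can be followed by paths and homotopies
in such neighborhoods of the sets $P_{D_e}(\zeta)$, uniquely up to
homotopy. A large circle in $\zeta$ is followed by a distant loop on which
$D$ winds once, hence by a loop going once around any given point. If a
point belonged to none of the sets, this loop could be contracted without
meeting it. So the sets cover the plane, and the continuity follows.

Finally, let $n$ be the winding number in the statement. Among triples
$(e,\zeta,\zeta')$ with $\zeta\ne\zeta'$, the loop
$(e,D_e^\sharp(\ka),D_e^\sharp(\ka'))$ is homotopic to one in which
$e=\zeta'=0$ and $\zeta$ goes $n$ times around a large circle. The latter
is followed by a pair of distinct points with relative winding number $n$.
The former is followed by the constant pair $(\ka,\ka')$. Thus $n=0$.
\end{proof}

Note that $D^\sharp\in W^{1,4}_{loc}$, with gradient equal to $\nabla D$ or
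to $0$ almost everywhere. Its fibers are connected. Hence it has degree one
on $O$ about every value taken in $O$ and not on $\del O$, and the preimages
of segments and rays are connected.

Next we magnify the second medium near a point $w$. For $\delta>0$ let
\[
\psi_e(\ka)=\Phi_2(w+\delta e,\ka),\qquad
s(\ka)=\max_{e\in\E}|\im(\psi_e-\psi_0)(\ka)|,
\]
where $\E\ni0$ is a fine enough finite net in the unit disc, depending on
$K$. From now on $C,c$ depend only on $K$. By quasisymmetry, for $|e|\le3$
and $d=|e'-e|$,
\begin{equation}\label{qs}
c\min(d^K,d^{1/K})\,s\le|\psi_{e'}-\psi_e|\le C\max(d^K,d^{1/K})\,s .
\end{equation}
The same bounds hold for the oscillation of $\im\psi_{e'}$ over
$e'\in B(e,d)$. For $e'\ne e$ the map $\psi_{e'}-\psi_e$ vanishes only at
$\ka=0$. It has degree one, as we see by moving $e'$ far away.

For $a>0$ choose a polygonal Jordan curve $\gamma_a$ around the origin on
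which $a\le s\le2a$. Then
\begin{equation}\label{level}
s\le2a\ \text{ inside }\gamma_a,\qquad s\ge ca\ \text{ outside }\gamma_a .
\end{equation}
The first bound is the maximum principle. For the second, \eqref{degree}
shows that outside $\gamma_a$ each $\psi_e-\psi_0$, $e\in\E$, is flat
wherever $s<ca$. So $s$ is locally constant on that set, which must be empty.

\begin{lemma}[An omitted disc]\label{omit}
Let $e_0\in\E$, $g_e=\psi_{e_0+e}-\psi_{e_0}$, $\rho>0$ and $C_1\geq1$.
Suppose that for $|e|\le2$ the maps $D_e=D-g_e$ are admissible of degree
one and satisfy $s\le C_1(\rho+|D_e|)$, and that $D=D^\sharp$. Then almost
every $\ka_0$ with
\[
\nabla\im D(\ka_0)\ne0,\qquad s(\ka_0)\ge\rho/2,\qquad|D(\ka_0)|\le C_1\rho
\]
is joined, by a continuum on which $s\ge c\rho$ and $|D|\le C\rho$, to a
point $\ka_*$ such that
\[
|D-D(\ka_*)|\ge c\rho\quad\text{on }\{s\le\mu\rho\}.
\]
Here $c,C,\mu>0$ depend only on $K$ and $C_1$.
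\end{lemma}
\begin{proof}
We may take $\rho=1$.

\emph{Step 1.} Let $|e|=1$ and $0<h<1$. We claim that on a connected set where
\begin{equation}\label{fold}
|D_e-D_e^\sharp|\ge h(1+|D_e|)
\end{equation}
the function $s$ varies by a factor of at most $C(h)$. Let $\ka$ be in the
set, put $m=1+|D_e(\ka)|$, and let $O$ be the component of
$D_e^{-1}(B(D_e(\ka),hm))$ containing $\ka$. It lies in the interior of a
fiber of $D_e^\sharp$, so $D_e$ has degree zero on it. On $O$ we have
$s\le Cm$. Hence $|g_{e'}-g_e|\le hm/4$ there for $|e'-e|\le\eps(h)$, and
$\deg(D_{e'},O,D_{e'}(\ka))=0$. So all these maps $D_{e'}$ are flat at
$\ka$. The oscillation of $\im g_{e'}$ over $B(e,\eps(h))$ is therefore
constant on our set, and \eqref{qs} gives the claim.

\emph{Step 2.} Let $c_0>0$ be small. Call a point $\ka$ with $s(\ka)\geq c$
\emph{bad} if for some $|e|=1$
\begin{equation}\label{bad}
|\im g_e(\ka)|<c_0,\qquad
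\operatorname{sign}(\re g_e(\ka))\,\re\big(D(\ka)-D_e^\sharp(\ka)\big)<c_0 ,
\end{equation}
and \emph{good} otherwise. The loop $e\mapsto D(\ka)-D_e^\sharp(\ka)$ has
the same imaginary part as $g_e(\ka)$. At a good point it stays outside
$B(0,c_0)$, and it is linearly homotopic to $g_e(\ka)$ in
$\C\setminus\{0\}$. So it winds once.

At a bad point we assume that $\re g_e(\ka)<0$, the other case being
symmetric. Put $\zeta=D_e^\sharp(\ka)$ and $Y=P_{D_e}(\zeta)$. The function
$q=D_e-\zeta$ is real on $Y$ and vanishes on $\del Y$. At points of $Y$
where $t=D-D(\ka)$ is real, we have
\begin{equation}\label{height}
\im g_e=\im g_e(\ka),\qquad q>t-c_0-\re g_e .
\end{equation}

\emph{Step 3.} Suppose that $|D(\ka)|\le C$ and that $s\ge c_1$ on
$D^{-1}(D(\ka)+[-c_1,c_1])$. We claim that $\ka$ is good if $c_0$ is small
in terms of $c_1$. If not, let $L=D^{-1}(D(\ka)+[0,\infty))$, and let $X$
be the component of the compact set $L\cap Y\cap\{\re g_e\le0\}$ which
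contains $\ka$. At each point of $X$, either $t\ge c_1$ or
$|\re g_e|\ge cc_1$. So \eqref{height} gives \eqref{fold} on $X$, with $h$
independent of $c_0$. Thus $X$ misses $\del Y$. By step 1, $s\ge c(h)$ on
$X$, so $\re g_e\ne0$ on $X$ when $c_0$ is small. But $L$ is closed,
connected and unbounded. Every component of a compact subset of $L$ must
reach the relative boundary of that subset, and we have a contradiction.

\emph{Step 4.} Condition \eqref{bad} is open in $e$, so it is enough to
test it on a countable dense set of $e$. Let $\ka_0$ be a point where $D$
and the corresponding $g_e$ are differentiable and satisfy the
admissibility condition. If $\ka_0$ is good, take $\ka_*=\ka_0$.

Suppose that it is bad. Then $q(\ka_0)>0$, so $\ka_0$ is interior to $Y$,
and $\nabla\im g_e=\nabla\im D\ne0$ at $\ka_0$. Both Jacobians are positive
there. Consequently the fibers of $D$ and $g_e^\sharp$ through $\ka_0$ are
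single points. Near $\ka_0$ the common level set of the imaginary parts
lies in a narrow double cone. In one half of it both $\re D$ and $\re g_e$
are below their values at $\ka_0$, and in the other half both are above.
The same is true of $\re g_e^\sharp$, since nearby fibers in this level set
are small, connected and miss $\ka_0$.

Let $L=D^{-1}(D(\ka_0)+[-2c_1,0])$, and let $X$ be the component of
$L\cap Y$ containing $\ka_0$. Every component of $X\setminus\{\ka_0\}$
accumulates at $\ka_0$, and $g_e^\sharp-g_e(\ka_0)$ is real and nonzero on
it. Hence $\re g_e^\sharp\le\re g_e(\ka_0)\le-c$ on $X$.

We have $|g_e^\sharp|\le Cs$ everywhere. Indeed, by \eqref{level} a point
$\ka\neq0$ lies inside $\gamma_a$ with $a=Cs(\ka)$. Since $\im g_e$ is not
constant inside $\gamma_a$, the boundary of the fiber through $\ka$ has a
point there. It follows that $s\ge c$ on $X$. By connectedness,
$\re g_e\le-c$ on $X$ when $c_0$ is small. These constants do not depend on
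$c_1$. For small $c_1$, \eqref{height} gives $q>0$ on $X$. Thus $X$ misses
$\del Y$, and so $X=L$. By step 3, any point $\ka_*$ with
$D(\ka_*)=D(\ka_0)-c_1$ is good, and $L$ is the required continuum.

\emph{Step 5.} Suppose that $s(\ka)\le\mu$ and $|D(\ka)-D(\ka_*)|<c_0/2$.
We claim that $|D_e^\sharp(\ka)-D_e(\ka)|<c_0/4$ for $|e|=1$, if $\mu$ is
small. Otherwise $D_e$ has degree zero on the component $O$ of
$D_e^{-1}(B(D_e(\ka),c_0/8))$ containing $\ka$, and step 1 gives
$s\le C\mu$ on $O$. Then $|g_e|<c_0/32$ on $O$, so $\deg(D,O,D(\ka))=0$.
This is impossible, because $D=D^\sharp$.

Hence $|D_e^\sharp(\ka)-D(\ka_*)|<c_0$ for $|e|=1$. Since $\ka_*$ is good,
$D_e^\sharp(\ka)-D_e^\sharp(\ka_*)$ winds once. This contradicts lemma
\ref{sharp}.
\end{proof}

For $\ka\neq0$ let $F_\ka=\Phi_2(\cdot,\ka)^{-1}\circ\Phi_1(\cdot,\ka)$.
These maps are $K^2$-quasiconformal and $F_\ka(z)=z+O(1)$ uniformly. So
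they and their inverses are equicontinuous. Fix $w$. Call a Jordan curve
$\Gamma$ around the origin \emph{free} for $z$ if
$\Phi_1(z,\cdot)-\Phi_2(w,\cdot)$ does not vanish on it and winds once. Let
\[
\varrho(z)=\sup_{\Gamma\text{ free}}\ \min_{\ka\in\Gamma}|F_\ka(z)-w|,
\]
with $\varrho(z)=0$ if there is no free curve. This function is continuous,
and it is positive for large $z$.

\begin{proposition}[Rigidity]\label{rigid}
The set $\{\varrho=0\}$ has empty interior.
\end{proposition}

The idea of the proof is as follows. If the set had interior, then
arbitrarily many trajectories $\ka\mapsto F_\ka(z)$ would pass by $w$, each
along its own band in the $\ka$-plane. One of these bands is thin, and a
passage across a thin band produces a negative degree.

\begin{proof}
Suppose not. Then the boundary of the set is infinite. Choose $N$ boundary
points. For every small $\delta$ there are points $z_1,\dots,z_N$ near
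them, separated independently of $\delta$, with $\varrho(z_i)=4r_0\delta$.
We use constants $r_0,r_1,\eta^{-1},r_2,\rho,S,N,L,\delta^{-1}$, each large
in terms of $K$ and the preceding ones. Put
\[
V_i=\Phi_1(z_i,\cdot),\qquad f_i(\ka)=\frac{F_\ka(z_i)-w}{\delta},
\qquad\text{so that }V_i(\ka)=\psi_{f_i(\ka)}(\ka).
\]

\emph{Step 1. Curves and paths.} By \eqref{recur}, each $z_i$ has nested
free curves $\Gamma_1,\Gamma_2,\dots$ tending to infinity on which
$|f_i|>3r_0$. By \eqref{degree}, every Jordan curve around $\Gamma_1$ on
which $f_i\ne0$ is free. So it has a point where $|f_i|\le4r_0$. Hence the
open set $\{|f_i|<5r_0\}$ contains a path across every annulus surrounding
$\Gamma_1$. By equicontinuity of $F_\ka^{-1}$ and \eqref{qs}, for small
$\delta$,
\begin{equation}\label{far}
|f_l|\le5r_0,\ l\ne i\quad\Longrightarrow\quad
|f_i|>5r_0\ \text{ and }\ |V_i-\psi_e|\ge Ls\ \ (e\in\E).
\end{equation}

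\emph{Step 2. Clearing a disc.} Fix $i$ and drop the index. For $|e|<3r_0$
the map $V-\psi_e$ has degree zero about $0$ between any two curves
$\Gamma_n$. So if $f$ takes the value $e$ outside $\Gamma_1$, then
$\im\psi_e=\im V$ at some rational $\ka\ne0$, by \eqref{degree}. These
values $e$ lie on countably many quasiconformal images of lines, a set of
area zero. Choose $t\in(2r_0,3r_0)$ such that they meet the circle $|e|=t$
in a set of length zero.

Let $O$ be a component of $\{|f|<t\}$ outside $\Gamma_1$. It is bounded. On
its outer boundary $f$ takes values in a totally disconnected set, so $f$
equals a constant $a$ there. After discarding some initial curves
$\Gamma_n$, we may assume that $O$ does not surround the origin, by
\eqref{far} and the paths of another index. Consider the locally finite
family of those $O$ which meet $\{|f|\le2r_0\}$. Fill in their holes, and
on each maximal filled set replace $f$ by $a$ and $V$ by $\psi_a$.

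All the maps $V-\psi_e$ remain admissible, by lemma \ref{admissible}. Now
$|f|\ge2r_0$ outside $\Gamma_1$. The set $\{|f|<5r_0\}$ has not decreased.
Nothing has changed on the curves $\Gamma_n$, or on any path which meets
one of them and had $|f|>5r_0$.

Let $C_2=C_2(K)$ be such that $|\psi_e-\psi_{e'}|\le C_2s$ for
$|e|,|e'|\le3$. Rescale $\Phi_1,\Phi_2$ and the $V_i$ so that $s\le\eta$
inside all the curves $\Gamma_1$. For large $r_0$, \eqref{qs} gives
\begin{equation}\label{lower}
|V_i-\psi_e|\ge2C_2(s-\eta)\quad\text{on }\C,\qquad e\in\E .
\end{equation}

\emph{Step 3. A thin band.} Let $A$ be the annulus between $\gamma_1$ and
$\gamma_S$. Take points $e'_1,e'_2,\dots$ in cyclic order on $|e'|=r_1$,
such that $|\psi_{e'}-\psi_{e'_m}|<\eta/4$ on $A$ for $e'$ on the arcs next
to $e'_m$. Their number does not depend on $N$ or $\delta$. Let
$\mathcal G$ be the finite family of maps $\psi_{e'_m}-\psi_e$, $e\in\E$.

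Take simple polygonal paths as in step 1 which start on $\gamma_1$, stay
outside it, and go so far that they meet a curve $\Gamma_n$ of every index
and reach $s\ge L$. Then \eqref{far} still holds on them after step 2.
Their initial arcs $\sigma_i$ across $A$ are disjoint. Number them
cyclically, and let $Q_i\subset A$ be the quadrilateral with sides
$\sigma_{i-1}$ and $\sigma_{i+1}$ which contains $\sigma_i$. Each
$G\in\mathcal G$ has degree one and is bounded on $A$ independently of $N$
and $\delta$. So $\int_A\det\nabla G$ is bounded in the same way. For large
$N$ there is an index $i$ such that $Q=Q_i$ satisfies
\begin{equation}\label{thin}
\int_Q\det\nabla G<\pi\eta^2/4\qquad\text{for all }G\in\mathcal G .
\end{equation}

Consider the subarc of $\sigma_i$ from the last point where $s=\rho$ to the
next point where $s=2\rho$. Since $s$ is not constant on it, there is
$e_0\in\E$ such that $\im(V_i-\psi_{e_0})$ is not constant on it. Put
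$D=(V_i-\psi_{e_0})^\sharp$, and let $g_e$ be as in lemma \ref{omit}. All
the maps $D-g_e$ are admissible. By the maximum principle for $s$, the
bound \eqref{lower} holds for $D$. Thus $|D|\ge c>\eta$ on $A$, and the
hypotheses of lemma \ref{omit} hold. On the two sides of $Q$ we have
$|D|\ge cL$. To see this, follow the side outward until it meets the
boundary of the fiber or reaches $s\ge L$, and use \eqref{far} or
\eqref{lower}.

Arbitrarily near our subarc there is a set of positive measure where
$\nabla\im D\ne0$. There $D=V_i-\psi_{e_0}=O(\rho)$. So lemma \ref{omit}
provides points $\ka_0$ and $\ka_*$. The value $\zeta_2=D(\ka_*)$ satisfies
\begin{equation}\label{avoid}
c\rho\le|\zeta_2|\le C\rho,\qquad
|D-\zeta_2|\ge c\rho\ \text{ on }\{s\le\mu\rho\}.
\end{equation}
The continuum from $\ka_0$ to $\ka_*$ cannot meet $\del Q$, because
$s\ge c\rho$ and $|D|\le C\rho$ on it. Together with the rest of
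$\sigma_i$, it joins $\ka_*$ to the outer end $I_3$ of $Q$ within
$\ol Q\cap\{s\ge c\rho\}$.

\emph{Step 4. Two crosscuts.} Let $G_m=\psi_{e'_m}-\psi_{e_0}$ and
$E_m=E_{G_m}(B(\zeta_2,\eta))$. By \eqref{qs},
\[
c\rho\,r_1^{-K}\le s\le C\rho\,r_1^{-1/K}\quad\text{on }E_m .
\]
So $E_m\subset A$, and on $E_m$ the function $s$ is smaller than both
$\mu\rho$ and the bound $c\rho$ at the end of step 3. The set
$E_m\cap E_{m+1}$ contains $E_{G_m}(B(\zeta_2,\eta/2))$. By \eqref{thin} it
contains a point $p_m\notin\ol Q$. Join $p_{m-1}$ to $p_m$ inside $E_m$ to
get a loop in $A$.

The function $\psi_{e'}(\ka)-\psi_{e_0}(\ka)$ winds once in $e'$ and once
in $\ka$. It stays near $\zeta_2$ while $e'$ goes around its circle and
$\ka$ goes around our loop. So the loop has winding number $-1$ about the
origin, and it crosses $Q$ from side to side. Since $p_m\notin\ol Q$, such
a crossing lies in a single $E_m$. We obtain $G=G_m$ and a simple crosscut
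$I_2$ of $Q$ on which $|G-\zeta_2|<\eta$.

Now keep $G$ fixed and repeat the construction with the sets
$E_G(B(\zeta,\eta))$, where $\zeta$ runs through a fine net on the circle
$|\zeta|=r_2$. On these sets $2<s\le Cr_2$. By \eqref{level} the new loop
separates $\gamma_1$ from $I_2$, as $\rho$ is large. It gives a crosscut
$I_1$ of $Q$, between the inner end and $I_2$, on which $|G-\zeta_1|<\eta$
for some $|\zeta_1|=r_2$.

\emph{Step 5. The degree count.} Let $Q'$ be the part of $Q$ between $I_1$
and $I_2$, and $Q''$ the part between $I_2$ and $I_3$. By steps 3 and 4,
$\ka_*\in Q''$. Let $T=G-\zeta_1$ on $\ol{Q'}$, and extend it continuously
to $\ol{Q''}$ so that $|T-\zeta_2|\le r_2+\eta$ there.

On $I_1$, on $I_3$ and on the two sides we have $|T|<|D|$. Since $D$ has no
zeros in $A$, the degree of $D-T$ about $0$ on the part of $Q$ between
$I_1$ and $I_3$ is zero. On $\del Q''$ we have $|D-\zeta_2|>r_2+\eta$,
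where on $I_2$ we use \eqref{avoid}. Therefore
\[
\deg(D-T,Q'',0)=\deg(D,Q'',\zeta_2)=1 .
\]
It follows that $\deg(D-G,Q',-\zeta_1)=-1$. But $D-G$ is admissible, and
this contradicts \eqref{degree}.
\end{proof}

We return to finite frequencies. Let
\[
d_{z,w}(k)=\log U_1(z,k)-\log U_2(w,k).
\]
The difference $U_1(z,\cdot)-U_2(w,\cdot)$ solves \eqref{dbar}. By the
similarity principle, either $d_{z,w}\equiv0$, or the zeros of $d_{z,w}$
are isolated and have positive index. One zero is $k=0$.

Fix $w$. The map $\log U_1(\cdot,1)=iz+O(1)$ is onto, so there is $z$ with
$d_{z,w}(1)=0$. Suppose that $d_{z,w}\not\equiv0$. Then for all $(z',w')$
near $(z,w)$ the function $d_{z',w'}$ has an isolated zero near $1$,
besides the one at $0$. By proposition \ref{rigid}, some $z'$ near $z$ has
a free curve $\Gamma$. Perturb $(z',w)$ to a pair for which (C1) holds. For
this pair, $d$ winds once on $R_j\Gamma$ when $j$ is large, although the
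curve encloses two zeros. Hence $d_{z,w}\equiv0$.

Such a $z$ is unique. Indeed, if $z'$ were another one, then
$\Phi_1(z,\cdot)-\Phi_1(z',\cdot)$ would be real by (C2), whereas it has
degree one. Exchanging the media, we see that $\{d_{z,w}\equiv0\}$ is the
graph of a bijection $w=F(z)$. The graph is closed and $F(z)=z+O(1)$, so
$F$ is a homeomorphism. Finally, (C2) and (C3) give
$\Phi_1(\cdot,1)=\Phi_2(\cdot,1)\circ F$. So $F$ is $K^2$-quasiconformal,
and theorem \ref{inverse} is proved.

\section{Determining the interior solutions}

To pass from the scattering solutions to all solutions we need one more
lemma.

\begin{lemma}\label{dense}
The real and imaginary parts of the traces $f_k=U(\cdot,k)|_{\del\Di}$,
$k\in\C$, span a dense subspace of $C(\del\Di)$.
\end{lemma}
\begin{proof}
We have $f_0=1$, and $I+\mathcal S_0\Lambda'$ is invertible modulo
constants. So it is enough to show that a real measure $\nu$ on $\del\Di$
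is zero if it annihilates the constants and all the functions
\[
p_k=(I+\mathcal S_0\Lambda')f_k
=e^{ikz}-(\mathcal S_k-\mathcal S_0)\Lambda'f_k .
\]
If $\nu\ne0$, let $n\ge1$ be the first index with $\int z^nd\nu\ne0$. By
\eqref{green} and \eqref{small},
\[
\int p_k\,d\nu=\frac{(ik)^n}{n!}\int z^nd\nu+O(|k|^{n+1}),
\]
which is not zero for small $k\neq0$.
\end{proof}

\begin{proof}[Proof of the theorem \ref{main}]
If $\Lambda_1=\Lambda_2$, then by theorem \ref{forward} the media have the
same $\tau$, and $U_1=U_2$ for $|z|\ge1$. By (H4) and analytic
continuation, the latter equality holds in a neighborhood of $\del\Di$
independent of $k$. So the map $F$ constructed in the previous section is
the identity outside a compact subset of $\Di$. The identity
$u_f^1=u_f^2\circ F$ holds for the traces in lemma \ref{dense}. By the
maximum principle it holds for all $f$. Conversely, if such an $F$ exists,
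then $u_f^1=u_f^2$ near $\del\Di$, and so $\Lambda_1=\Lambda_2$.
\end{proof}

\section{Concluding Remarks}

The distortion of $F$ is bounded in terms of the Harnack constants only.
The size of these constants does not enter the construction of $U$ or the
bound $|\tau|\le1$, which rest on the maximum principle. It is needed to
show that the high frequency limits are quasiconformal. The cloaking
examples in \cite{ALP} show that some restriction on the degeneracy of a
medium is unavoidable.

Theorem \ref{main} identifies the solutions defined in all of $\Di$. If
both media have the Runge approximation property on discs, it follows that
$F$ also carries local solutions to local solutions. We have not derived
that property from (H1)--(H4).

The first steps of the method are constructive: one solves \eqref{bie} and
computes $\tau$ from \eqref{dbar}. The last step is not, because the
recurrent limit comes from a compactness argument. In this generality the
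proof gives neither a reconstruction algorithm nor a modulus of stability.

\end{document}
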